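\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\lint}{\llbracket}
\newcommand{\rint}{\rrbracket}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gb}{\beta}
\newcommand{\gL}{\Lambda}
\newcommand{\gep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\fr}{\mathrm{f}}
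\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tf}{\textsc{f}}

\title[Wetting for Solid-on-Solid at all temperatures]{Wetting for Solid-on-Solid at all temperatures:\\ the critical point and the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Solid-on-Solid surface on $\bbZ^d$ at inverse temperature $\gb$, above a hard wall which pays a reward $h$ for each contact. We prove that for every $d\ge2$ and every $\gb>0$ the wetting point is
$$h_w(\gb)=\log\Big(\frac{e^{2d\gb}}{e^{2d\gb}-1}\Big).$$
This formula was previously known only at low temperature. We also determine the critical exponent of the free energy at every temperature. It equals $(2d-1)/(d-1)$ when $d\ge3$, and $3$ in the whole localized phase when $d=2$. In the rough phase it is larger than $3$, and it is an explicit function of the effective variance of the surface, of the type predicted by Br\'ezin, Halperin and Leibler.
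\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation: wetting by a fluctuating interface}

An interface lying above an attractive wall gains energy by touching the wall and gains entropy by moving away from it. The wetting transition is the point where the attraction becomes strong enough to bind the interface.

For a rough interface in three-dimensional space, renormalization arguments \cite{BHL,FH} predict an unusual behavior, governed by a \emph{capillary parameter} $\omega$ which compares the fluctuations of the interface with the range of the attraction. When $\omega<2$, the fluctuations should not move the transition, but the critical exponents should vary continuously with $\omega$. When $\omega>2$, the transition itself should move. We establish the first scenario for the Solid-on-Solid (SOS) model, and we show that the second one never occurs for it.

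\subsection{Wetting for the Solid-on-Solid model}

The SOS surface on $\bbZ^2$ is localized at low temperature and rough at high temperature \cite{FS}, and the transition between these regimes is sharp \cite{Lam}. On $\bbZ^d$ with $d\ge3$ it is always localized \cite{BFL}.

Chalker \cite{Cha} proved that the wetting point satisfies $h_w(\gb)\ge-\log(1-e^{-4\gb})$ in dimension two. After the perturbative study \cite{ADM}, Lacoin \cite{L1} proved that equality holds when $\gb$ is large enough for a Peierls sum to converge. He showed that the free energy then vanishes like $(h-h_w)^3$, and he found a sharp equivalent for large $\gb$. He also indicated how to treat $d\ge3$ at low temperature, and suggested that for $d\ge3$ the formula for $h_w$ may hold for all $\gb$. Later works describe the layering transitions \cite{L2}, the height of the surface below and at $h_w$ \cite{FY,CGL}, and the effect of disorder \cite{Choi}. All of them assume that $\gb$ is large.

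We remove this assumption.
\begin{itemize}
\item[(A)] Chalker's bound is the exact wetting point for all $\gb>0$, in every dimension $d\ge2$.
\item[(B)] The critical exponent of the free energy exists for all $\gb>0$, and we identify it. In dimension two it equals $3$ if and only if the free surface is localized.
\end{itemize}

We start from the representation of the partition function found in \cite{L1}. Contour estimates are replaced by a comparison principle which comes from the inequality of Regev and Stephens-Davidowitz \cite{RSD}. That inequality was brought to height functions in \cite{AHPS}. We also need the large-scale covariance of the surface, which we obtain from reflection positivity \cite{FILS}. The closest results on this last point are the Gaussian scaling limits recently obtained for the discrete Gaussian model in its whole rough phase \cite{OAI} and for the six-vertex model \cite{DKLM}. They concern other models, and we do not use them.

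\section{Model and results}

\subsection{The free surface}

For a finite $\gL\subset\bbZ^d$, a boundary condition $\psi$ and $\phi\in\bbZ^\gL$ extended by $\psi$ outside $\gL$, set
$$\cH^\psi_\gL(\phi):=\sum_{x\sim y,\ \{x,y\}\cap\gL\ne\emptyset}|\phi(x)-\phi(y)|,\qquad
\bP^\psi_\gL(\phi):=\frac{e^{-\gb\cH^\psi_\gL(\phi)}}{\cZ^\psi_\gL},$$
where each edge is counted once. We omit $\psi$ when it is zero, and we write $N$ in place of $\gL_N:=\lint1,N\rint^d$ in subscripts. For connected $\gL$, the \emph{free} measure $\bP^\fr_\gL$ is defined on height functions modulo constants, by keeping only the edges with both ends in $\gL$. Constants $c,C>0$ may depend on $\gb$ and $d$.

Let $d=2$. We define the \emph{effective variance} and the \emph{capillary parameter} by
\begin{equation}\label{defv}
v(\gb):=\lim_{N\to\infty}\frac1{N^2}\bE^\fr_N\Big[\Big(\sum_{y=1}^N\big(\phi(N,y)-\phi(1,y)\big)\Big)^2\Big],\qquad
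\omega(\gb):=\frac{4\gb^2v(\gb)}{\pi}.
\end{equation}
The limit exists by Proposition \ref{spectral}. We call the surface \emph{localized} if $\sup_\gL\bE_\gL[\phi(0)^2]<\infty$, and \emph{rough} otherwise. The following result is used only for Theorem \ref{order}.

\begin{theorema}[Lammers \cite{Lam}]\label{dicho}
Let $d=2$. If the surface is localized, then $\bP_\gL$ converges locally to a measure $\bP$ as $\gL\uparrow\bbZ^2$, and $\bE[\mathrm{sign}\,\phi(x)\,\mathrm{sign}\,\phi(y)]$ decays exponentially in $|x-y|$. If it is rough, then $\bE_{\lint-N,N\rint^2}[\phi(0)^2]\ge c_0\log N$ for large $N$, where $c_0>0$ is universal.
\end{theorema}

\subsection{The surface above a wall}

For $h\in\bbR$, let $\bP_{\gL,h}$ be the probability on $\bbZ_+^\gL$ with weights $e^{-\gb\cH_\gL(\phi)+h|\phi^{-1}\{0\}|}$, and let $\cZ_{\gL,h}$ be its partition function. The free energies
$$\tf(\gb):=\lim_{N\to\infty} N^{-d}\log\cZ_N,\qquad \tf(\gb,h):=\lim_{N\to\infty} N^{-d}\log\cZ_{N,h}$$
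exist by superadditivity \cite{L1}. The wetting point is $h_w(\gb):=\sup\{h:\tf(\gb,h)=\tf(\gb)\}$. We set
$$h_*:=\log\Big(\frac{e^{2d\gb}}{e^{2d\gb}-1}\Big),\qquad \bar\tf(u):=\tf(\gb,h_*+u)-\tf(\gb).$$

\subsection{Main results}

\begin{theorem}\label{main}
For every $d\ge2$ and every $\gb>0$, we have $h_w(\gb)=h_*$.
\end{theorem}

\begin{theorem}\label{expo}
Let $d=2$ and $\gb>0$. Then $0\le\omega(\gb)\le6/\pi<2$, and
$$\lim_{u\to0+}\frac{\log\bar\tf(u)}{\log u}=\nu(\omega(\gb)),\qquad
\nu(\omega):=\begin{cases}\dfrac{12}{4-3\omega}&\text{if }0\le\omega\le8/9,\\[3mm]
\dfrac{2}{(\sqrt2-\sqrt\omega)^2}&\text{if }8/9\le\omega<2.\end{cases}$$
\end{theorem}

\begin{theorem}\label{order}
If $d\ge3$, or if $d=2$ and the surface is localized, then
$$cu^{\frac{2d-1}{d-1}}\le\bar\tf(u)\le Cu^{\frac{2d-1}{d-1}}\qquad\text{for all }u\in(0,1].$$
If $d=2$ and the surface is rough, then $\omega(\gb)\ge8c_0\gb^2$, and hence $\nu(\omega(\gb))>3$.
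\end{theorem}

\begin{rem}
The second expression for $\nu$ is the one predicted in \cite{BHL} for the intermediate regime. The first differs from the prediction for small $\omega$ because the repulsion here decays $3/2$ times as fast as the attraction, instead of twice as fast. In the rough phase Theorem \ref{main} rests on the numerical bound $\omega<2$, which we derive from $\pi>3$.
\end{rem}

\begin{rem}
We do not compute $\omega(\gb)$, and we do not decide which of the two expressions applies at a given rough temperature. We also do not extend the sharp equivalent of \cite{L1}, or the layering transitions of \cite{L2}, beyond low temperature.
\end{rem}

\section{The mechanism of the transition}

\subsection{Removing the wall}

Let $\bar H(\Gamma):=\log\cZ_{\Gamma,0}-h_*|\Gamma|$, and let $e(\Gamma)$ be the number of edges with both ends in $\Gamma$. For $\phi\in\bbZ^\gL$ set
$$\cA:=\{x\in\gL:\phi(x)\le0\},\qquad\Phi_u(\phi):=u|\cA|-\bar H(\cA).$$
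The next lemma is from \cite[Section 3.1]{L1}. We recall its proof.

\begin{lemma}\label{rep}
We have $\cZ_{\gL,h_*+u}=\cZ_\gL\,\bE_\gL[e^{\Phi_u}]$. Under the probability proportional to $e^{\Phi_u}\bP_\gL$, the positive part $\phi_+$ has law $\bP_{\gL,h_*+u}$. Moreover $c_1e(\Gamma)\le\bar H(\Gamma)\le c_2e(\Gamma)$ for some $c_1,c_2>0$.
\end{lemma}

\begin{proof}
We have $\cH_\gL(\phi)=\cH_\gL(\phi_+)+\cH_\cA(\phi_-)$. Summing over $\phi_-$ produces the factor $e^{\bar H(\cA)+h_*|\cA|}$, which proves the first two claims. The function $\bar H$ is superadditive, zero on singletons and positive on pairs of neighbors. Since $\Gamma$ contains $e(\Gamma)/4d$ disjoint edges, the lower bound follows. For the upper bound, $\bar H$ is additive over connected components. If $\Gamma$ is connected and $|\Gamma|\ge2$, keeping only a spanning tree attached to the boundary gives $\cZ_{\Gamma,0}\le\coth(\gb/2)^{|\Gamma|}$, and $|\Gamma|\le2e(\Gamma)$.
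\end{proof}

In particular $\bar\tf(0)\le0$. As $\bar\tf$ is continuous, Theorem \ref{main} follows once we show that $\bar\tf(u)>0$ for $u>0$.

\subsection{The optimal strategy in dimension two}

Throughout the paper,
\begin{equation}\label{param}
\kappa:=4\gb,\qquad g:=\frac v{2\pi},\qquad a:=\min\Big(\frac32,\sqrt{\frac2\omega}\Big),\qquad z_*:=\frac2a+a\omega,
\end{equation}
so that $\omega=g\kappa^2/2$. For $0\le\omega<2$ one checks that
\begin{equation}\label{algebra}
\begin{gathered}
z_*>2\omega,\qquad z_*\ge2a\omega,\qquad a^2\omega\le2,\qquad \nu(\omega)=\frac2{2+\omega-z_*},\\
az_*-a^2\omega=a^2\omega+\tfrac32(z_*-2a\omega)=2.
\end{gathered}
\end{equation}

The rest of this subsection is heuristic. At scale $L$ the surface should look like a Gaussian field of variance $g\log L$, with one difference: a single site can be pulled down at a cost $\kappa$ per unit of height, and a pair at a cost $3\kappa/2$. Place the surface at height $\kappa^{-1}z\log L$ and keep it flat on scales larger than $L$. This costs about $L^{-2}$ per site. If $z>2\omega$, contacts are mostly isolated spikes, of density $L^{\omega-z}$. Pairs of adjacent contacts, which are penalized, have density $L^{-2}$ when $z=z_*$. The free energy should then be $\max_L(uL^{\omega-z_*}-L^{-2})\approx u^{\nu(\omega)}$.

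\subsection{Organization of the paper}

Section \ref{prelim} collects estimates on the surface without a wall. The longer proofs are in Appendices \ref{appA} and \ref{appB}. Section \ref{lower} proves the lower bound on $\bar\tf$ in Theorem \ref{expo}, and thus Theorem \ref{main} for $d=2$. Section \ref{upper} proves the upper bounds. Section \ref{loc} completes the proof of Theorem \ref{order}, and thus of Theorem \ref{main} for $d\ge3$.

\section{Preliminaries}\label{prelim}

\subsection{Order and boundary conditions}

The measures $\bP^\psi_\gL$ and $\bP_{\gL,h}$ satisfy the FKG lattice condition. They are therefore positively associated, and $\bP_\gL^\psi$ increases stochastically with $\psi$. Let $b(A)$ be the number of edges leaving $A$. By symmetry and FKG, $\bP_\gL[\phi\ge0\text{ on }A]\ge2^{-|A|}$. Adding $n\ind_A$ to $\phi$ gives
\begin{equation}\label{spike}
\bP_\gL[\phi\ge n\text{ on }A]\ge2^{-|A|}e^{-\gb b(A)n}\qquad(A\subset\gL,\ n\in\bbZ_+).
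\end{equation}
We also use the obvious bound
\begin{equation}\label{bc}
\big|\log\big(\dd\bP^\psi_N/\dd\bP_N\big)\big|\le CN^{d-1}\|\psi\|_\infty,
\end{equation}
and the entropy inequality $\bbE[F]\le\Ent(\bbP|\bP)+\log\bE[e^F]$.

\subsection{Comparison of exponential moments}

Orient the edges in the positive coordinate directions. A \emph{current} is a real function $j$ on edges. For a finite edge set $E$ and a subspace $U\subset\bbR^E$, let $\bP_U$ be the probability on $U\cap\bbZ^E$ proportional to $e^{-\gb\|\eta\|_1}$. The law of $\nabla\phi$ with zero or free boundary condition has this form. Set
$$\Psi_U(j):=\log\bE_U[e^{\langle j,\eta\rangle}]\in[0,\infty],\qquad V_U(j):=\bE_U[\langle j,\eta\rangle^2].$$
We write $\Psi^\fr_\gL$ and $V^\fr_\gL$ for the free measure, with $j$ restricted to the edges of $\gL$. Part (i) of the next lemma is a form of the monotonicity in \cite{AHPS}. See \cite{Sel} for a similar use of FKG with Gaussian mixtures.

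\begin{lemma}\label{compare}
(i) If $U\subset U'$, then $\Psi_U\le\Psi_{U'}$ and $V_U\le V_{U'}$.

(ii) We have $\Psi_U\ge V_U/2$.

(iii) There are $r_e\ge0$ such that $V_U(j)\le\sum_er_ej_e^2$ for all $j$, and $\sum_er_e\le\gb^{-2}(|E|+\dim U)$.
\end{lemma}

\begin{proof}
We have $e^{-\gb|x|}=\int_0^\infty e^{-x^2/2s}\varpi(\dd s)$ with $\varpi(\dd s)=\gb(2\pi s)^{-1/2}e^{-\gb^2s/2}\dd s$. Let $q(\eta)$ be the squared distance from $\eta$ to $U$. For $\lambda\ge0$, give $(\eta,s)\in(U'\cap\bbZ^E)\times(0,\infty)^E$ the weight
$$\exp\Big(-\lambda q(\eta)-\sum_e\frac{\eta_e^2}{2s_e}\Big)\prod_e\varpi(\dd s_e).$$
The law of $\eta$ is $\bP_{U'}$ for $\lambda=0$, and tends to $\bP_U$ as $\lambda\to\infty$. Given $s$, it is a centered Gaussian law $\gamma_s$ on a lattice. For such a law and linear forms $X,Y$, \cite[Theorem 2.1]{RSD} states, after completing the squares, that
$$\gamma_s[e^{X+Y}]\,\gamma_s[e^{X-Y}]\ge\gamma_s[e^X]^2\,\gamma_s[e^Y]^2.$$
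Taking $Y=X$ and iterating gives $\log\gamma_s[e^X]\ge\lim_n4^n\log\gamma_s[e^{X/2^n}]=\gamma_s[X^2]/2$. Jensen's inequality then yields (ii).

Expanding to second order in $Y$, and then in $X$, gives
$$\gamma_s[e^XY^2]\ge\gamma_s[e^X]\gamma_s[Y^2],\qquad\gamma_s[X^2Y^2]\ge\gamma_s[X^2]\gamma_s[Y^2].$$
Differentiating in the variables $1/s_e$, we deduce that $\gamma_s[e^X]$ and $\gamma_s[q]$ increase with $s$, and that the density of $s$ with respect to $\varpi^{\otimes E}$ is log-supermodular. So $e^X$ and $q$ are positively correlated given $s$, and by FKG their conditional means are positively correlated too. Hence the mean of $e^X$ decreases with $\lambda$. This proves (i), the claim on $V$ following by letting $j\to0$.

For (iii) take $U'=U$. By Poisson summation, $\gamma_s[e^X]$ is at most its analogue for the continuous Gaussian law on the span of the lattice. Thus $\gamma_s[\langle j,\eta\rangle^2]\le\sum_es_ej_e^2$ and $\gamma_s[\sum_e\eta_e^2/s_e]\le\dim U$. Differentiating the mixture formula in $\gb$ and in $x$ gives
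$$\bE[s_e\mid\eta]=\gb^{-2}(1+\gb|\eta_e|),\qquad\bE[\eta_e^2/s_e\mid\eta]=\gb|\eta_e|.$$
So $r_e:=\bE[s_e]$ has the required properties.
\end{proof}

We use (i) in three ways. First, $\bE_\gL[e^{\langle f,\phi\rangle}]$ increases with $\gL$ for every $f$. Second, we can \emph{cut} the graph. If $\Psi$ refers to a measure with zero or free boundary condition on a graph containing disjoint connected sets $\gL^{(i)}$, then
\begin{equation}\label{cut}
\Psi(j)\le\sum_i\Psi^\fr_{\gL^{(i)}}(j)+\sum_{e\text{ in no }\gL^{(i)}}\Psi_0(j_e),
\end{equation}
and similarly for $V$. Here $\Psi_0$ corresponds to a single edge, and is finite on $(-\gb,\gb)$. Third, cutting all edges gives, for each $\gb'<\gb$,
\begin{equation}\label{crude}
V(j)\le C\|j\|_2^2,\qquad\text{and}\qquad\Psi(j)\le C_{\gb'}\|j\|_2^2\quad\text{if }\|j\|_\infty\le\gb'.
\end{equation}

\subsection{The free state in dimension two}

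By \eqref{cut}, $\Psi^\fr_\gL(j)$ decreases with $\gL$ for finitely supported $j$. Hence $\bP^\fr_\gL$ converges, as $\gL\uparrow\bbZ^2$, to a measure $\mu$ on gradients which does not depend on the exhaustion. Variances converge as well. The measure $\mu$ has all the symmetries of the lattice and is invariant under $\phi\mapsto-\phi$. Its conditional law in a finite set $\gL$, given the heights $\psi$ outside, is $\bP^\psi_\gL$.

Let $\vartheta$ be the reflection in a horizontal or vertical lattice line. Let $F$ be a bounded local function of the gradients in one of the two closed half-planes. In a symmetric free box, the two halves are independent and equally distributed given the gradients on the line. Therefore
\begin{equation}\label{RP}
\mu[F\cdot F\circ\vartheta]\ge\mu[F]^2.
\end{equation}

\begin{proposition}\label{spectral}
The limit in \eqref{defv} exists and $v\le3/(2\gb^2)$, that is $\omega\le6/\pi$. There is a function $S\ge0$ such that, for every finitely supported $f$ with zero sum,
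\begin{equation}\label{fourier}
\mu[\langle f,\phi\rangle^2]=\int_{[-\pi,\pi]^2}S(\xi)|\hat f(\xi)|^2\frac{\dd\xi}{(2\pi)^2},
\qquad\text{and}\qquad\liminf_{\xi\to0,\ \xi_1\xi_2\ne0}|\xi|^2S(\xi)\ge v.
\end{equation}
\end{proposition}

The proof is in Appendix \ref{appA}.

\subsection{Exponential moments of local averages}

For a square $Q$ of side $r$, let $\bar\phi_Q$ be the average of $\phi$ on $Q$, and let $Q^\circ$ be a central square of side $\lceil r/2\rceil$. We consider two types of sets $A$ as $r\to\infty$.
\begin{itemize}
\item[(S)] $A$ is connected and has at most three sites. Then $\bar\phi_A$ is the average in which each site is weighted by its number of edges leaving $A$. We set $\theta=0$ and require $|t|<\gb b(A)$.
\item[(L)] $A$ is a square of side $r'=r^{\theta+o(1)}$ with $\theta\in(0,1)$, and $t\in\bbR$ is arbitrary.
\end{itemize}
In case (S), $b(A)$ equals $4$, $6$ or $8$. In both cases $t$ is fixed, and all estimates are uniform in the position of $A$.

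\begin{proposition}\label{moments}
(i) If $A\subset Q^\circ$ is of type (S) or (L), then
$$\max\Big(\log\bE^\fr_Q\big[e^{t(\bar\phi_A-\bar\phi_Q)}\big],\ \log\bE_Q\big[e^{t\bar\phi_A}\big]\Big)\le\Big((1-\theta)\frac{gt^2}2+o(1)\Big)\log r.$$

(ii) If $A\subset Q$ is a single site or is of type (L), then
$$\mu[(\bar\phi_A-\bar\phi_Q)^2]\ge((1-\theta)g-o(1))\log r.$$

(iii) For any square $A\subset Q$ of side $r'\ge1$ and any $|t|\le cr'$,
$$\log\bE^\fr_Q\big[e^{t(\bar\phi_A-\bar\phi_Q)}\big]\le Ct^2(1+\log(r/r')).$$
\end{proposition}

The proof is in Appendix \ref{appB}.

\section{The critical point and the lower bound in dimension two}\label{lower}

\begin{proposition}\label{low}
For $d=2$ and every $\gb>0$, we have $\bar\tf(u)\ge u^{\nu(\omega)+o(1)}$ as $u\to0+$.
\end{proposition}

\subsection{Flattening the surface by reflections}

The measure $\mu$ has no preferred height, so we measure the position of the wall from a local average. The next lemma shows that this costs only $O(\log L)$ per block. Let $B:=\lint0,L\rint^2$, $n:=\kappa^{-1}z_*\log L$ and $X_x:=\bar\phi_B-\phi(x)$. Set
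$$p_1:=\min_{x\in B}\mu[X_x\ge n],\qquad p_2:=\max_{x,y\in B,\ x\sim y}\mu[X_x\ge n,\ X_y\ge n].$$

\begin{lemma}\label{flatten}
For $u>0$ and $L\ge2$, we have $\bar\tf(u)\ge\frac14up_1-Cp_2-CL^{-2}\log L$.
\end{lemma}

\begin{proof}
Let $m:=\lfloor\bar\phi_B-n\rfloor$ and $\cA_B:=\{x\in B:\phi(x)\le m\}=\{x\in B:X_x\ge n\}$. Define
$$\Phi_B:=u\,\big|\cA_B\cap\lint1,L-1\rint^2\big|-c_2e(\cA_B).$$
Let $Y\in\bbZ^5$ list the values of $\phi-m$ at the four corners of $B$, and $\max_B|\phi-m|$. Both $\Phi_B$ and $Y$ are functions of the gradients in $B$. Since $\mu[|Y|]\le CL^2$, the Shannon entropy of $Y$ is at most $C\log L$. By Jensen's inequality,
$$\log\mu[e^{\Phi_B}\ind_{\{Y=y\}}]\ge\mu[\Phi_B\mid Y=y]+\log\mu[Y=y].$$
Averaging over the law of $Y$, we find a value $y$ such that $F:=e^{\Phi_B}\ind_{\{Y=y\}}$ satisfies $\log\mu[F]\ge\mu[\Phi_B]-C\log L$.

Let $N=2^iL$. Reflect $F$ into each of the $4^i$ blocks of $\lint0,N\rint^2$, and let $F_N$ be the product of the copies. Applying \eqref{RP} $2i$ times gives $\mu[F_N]\ge\mu[F]^{4^i}$.

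Suppose that $F_N\ne0$. Two adjacent blocks share a corner, which is the image of the same corner of $B$. They therefore have the same level $m$. This common level is determined by $\phi(0)$ and $y$, and we shift the heights so that it is $0$. Then $|\phi|\le y_5$ on $\lint0,N\rint^2$. By Lemma \ref{rep}, $F_N\le e^{\Phi_u}$, with $\Phi_u$ computed in $\gL_{N-1}$. Conditioning on the heights outside $\gL_{N-1}$ and using \eqref{bc}, we get
$$\mu[F]^{N^2/L^2}\le e^{Cy_5N}\,\bE_{N-1}[e^{\Phi_u}].$$
Letting $N\to\infty$ gives $\bar\tf(u)\ge L^{-2}(\mu[\Phi_B]-C\log L)$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{low}}

Let $Q$ be a square of side $4L$ with $B\subset Q^\circ$. By Proposition \ref{moments}(iii), each exponential moment of $\bar\phi_B-\bar\phi_Q$ is bounded as $L\to\infty$. By H\"older's inequality and \eqref{cut}, Proposition \ref{moments}(i) therefore holds under $\mu$ with $\bar\phi_B$ in place of $\bar\phi_Q$. Apply it to a pair of neighbors, with $|t|$ increasing to $a\kappa\le6\gb$. By Markov's inequality and \eqref{algebra},
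$$p_2\le L^{-az_*+a^2\omega+o(1)}=L^{-2+o(1)}.$$

For $X=X_x$, Lemma \ref{compare}(ii) and Proposition \ref{moments}(ii) provide the matching lower bound:
$$\mu[e^{tX}]=L^{gt^2/2+o(1)}\qquad(0<t<\kappa).$$
Fix $0<t<t'<\kappa$. Since $z_*>2\omega$, we have $n>g\kappa\log L$. Hence
$$\mu[e^{tX};X>n]\le e^{-(t'-t)n}\mu[e^{t'X}]=o(\mu[e^{tX}]).$$
As $X$ is symmetric, $\mu[e^{tX};0\le X\le n]\ge\frac14\mu[e^{tX}]$ for large $L$.

Lowering $\phi(x)$ by an integer $l\le|B|$ increases $X$ by at least $l-1$, and increases the energy by at most $4l$. So for integers $0\le i\le n$,
$$\mu[i\le X<i+1]\le Ce^{\kappa(n-i)}\mu[X\ge n].$$
Summing over $i$ gives $\mu[e^{tX};0\le X\le n]\le C(n+1)e^{\kappa n}\mu[X\ge n]$. Letting $t\uparrow\kappa$, we obtain $p_1\ge L^{\omega-z_*-o(1)}$.

Lemma \ref{flatten} now yields
$$\bar\tf(u)\ge uL^{\omega-z_*-o(1)}-L^{-2+o(1)}.$$
Take $L=\lceil u^{-\nu(\omega)/2-\gep}\rceil$ with $\gep>0$. By \eqref{algebra} the right-hand side exceeds $L^{-2}$ for small $u$. \qed

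\section{Upper bounds on the free energy}\label{upper}

\subsection{A bound valid in all dimensions}

For $d=2$ the following is \cite[Proposition 7.1]{L1}. We give a short proof for all $d$.

\begin{proposition}\label{easy}
For $d\ge2$, $\gb>0$ and $u\in(0,1]$, we have $\bar\tf(u)\le Cu^{(2d-1)/(d-1)}$.
\end{proposition}

\begin{proof}
Let $h=h_*+u$. By Lemma \ref{rep} and Jensen's inequality,
$$\log\bE_N[e^{\Phi_u}]\le\bE_{N,h}\big[u|\cA|-c_1e(\cA)\big].$$
Let $x$ be a site whose neighbors are in $\gL_N$, and let $k\ge1$. If all these neighbors have height at least $k$, then $\phi(x)=0$ has conditional probability at most $e^{h-2d\gb k}$. If $\phi(x)=0$ and a neighbor has height $i<k$, then lowering this neighbor to $0$ increases the energy by at most $(2d-2)i$. Summing over $x$, we get
$$\bE_{N,h}[|\cA|]\le CN^de^{-2d\gb k}+Ce^{(2d-2)\gb k}\bE_{N,h}[e(\cA)]+CN^{d-1}.$$
For small $u$, take the largest $k$ with $Cue^{(2d-2)\gb k}\le c_1$. Then $\bar\tf(u)\le Cue^{-2d\gb k}\le C'u^{(2d-1)/(d-1)}$.
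\end{proof}

This completes the proof of Theorem \ref{expo} when $\omega=0$. In the rest of this section $d=2$ and $\omega>0$.

\subsection{Clusters above a level}

We must show that the surface cannot suppress its fluctuations cheaply. Our tool is the Fortuin--Kasteleyn representation of the signs of $\phi-k$, used in \cite{LO,Lam}.

Consider an SOS measure on a finite connected subgraph of $\bbZ^2$, with the heights of some vertices frozen. Fix a level $k\in\bbZ$. Given $\phi$, declare each edge $xy$ \emph{open} independently with probability $1-e^{-2\gb(\min(\phi(x),\phi(y))-k)_+}$. Let $D$ be a set containing the frozen vertices. Let $\cC$ consist of $D$ and of the vertices joined to $D$ by open paths. To \emph{explore from $D$} is to reveal $\cC$, the heights on $\cC$ and the states of the edges meeting $\cC$.

If $\phi(x)\ge k$, a closed edge $xy$ has joint weight $e^{-\gb(\phi(x)-k)}e^{-\gb|\phi(y)-k|}$. If $\phi(x)\le k$, the edge is always closed. This proves the following Markov property.
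\begin{itemize}
\item[(M)] Given the exploration, $\phi$ outside $\cC$ is an SOS field with boundary condition $\min(\phi,k)$ on $\cC$.
\end{itemize}

Given $s\in[0,r]$, call a square $Q$ of side $r$ \emph{bad} if $\bar\phi_Q\le k-s$ and $Q$ contains an open path whose ends are at $\ell^\infty$ distance at least $r/5$. For large $r$, if $\bar\phi_Q\le k-s$ and $Q$ is not bad, then no open path joins the inner boundary of $Q$ to $Q^\circ$.

\begin{lemma}\label{bad}
Suppose that all frozen heights are at least $k$. Then $m$ given disjoint squares of side $r$ are all bad with probability at most $(r^2e^{-cs^2})^m$.
\end{lemma}

\begin{proof}
Call the squares $Q_i$. By a union bound, we may fix the starting point $x_i\in Q_i$ of each path. Explore from the frozen vertices and the $x_i$. The existence of the paths is determined by the exploration. When they exist, $\phi\ge k$ on $\cC$. By (M), $\phi':=(\phi-k)\ind_{\cC^c}$ is then an SOS field vanishing on $\cC$. If all the squares are bad, then $\sum_i\bar\phi'_{Q_i}\le-ms$.

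The path in $Q_i$ meets at least $r/5$ columns, or as many rows. In the first case, move the uniform mass on $Q_i$ horizontally so that it is spread evenly on these columns, then vertically onto the path. The second case is symmetric. This gives $\sum_i\bar\phi'_{Q_i}=\langle j,\nabla\phi'\rangle$ with $\|j\|_\infty\le C/r$ and $\|j\|_2^2\le Cm$. By \eqref{crude}, the conditional probability is at most $e^{-tms+Ct^2m}$ for $0\le t\le cr$. Take $t$ to be a small multiple of $s$.
\end{proof}

We deduce that a zero boundary condition does not reduce the fluctuations to leading order.

\begin{proposition}\label{dirichlet}
Let $Q^\circ\subset\gL\subset Q$, let $A\subset(Q^\circ)^\circ$ be of type (L), and fix $y>0$. Uniformly in $\gL$ and $A$,
$$\bP_\gL\big[\bar\phi_A\le-y\log(r/r')\big]\ge(r/r')^{-y^2/(2g)-o(1)}.$$
\end{proposition}

\begin{proof}
By the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}, it suffices to prove that
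$$\log\bE_\gL[e^{t\bar\phi_A}]=(gt^2/2+o(1))\log(r/r')\qquad\text{for every }t\in\bbR.$$
We may assume $t>0$. The left-hand side increases with $\gL$, so the upper bound follows from Proposition \ref{moments}(i). For the lower bound we may take $\gL=Q^\circ$. After renaming this square, we must bound $\bE_Q[e^{t\bar\phi_A}]$ from below for $A\subset Q^\circ$.

Let $X:=\bar\phi_A-\bar\phi_Q$. Since free variances decrease with the domain, Lemma \ref{compare}(ii) and Proposition \ref{moments}(ii) give $\bE^\fr_Q[e^{tX}]\ge(r/r')^{gt^2/2-o(1)}$. It is thus enough to show that
\begin{equation}\label{freedir}
\bE^\fr_Q[e^{tX}]\le r^{o(1)}\bE_Q[e^{t\bar\phi_A}].
\end{equation}

Let $\hat\bP$ be the infinite measure on $\bbZ^Q$ which gives to each height function the $\bP^\fr_Q$ probability of its class. Take $k=0$, $s=(\log r)^{2/3}$ and $s'=(\log r)^2$. The restriction of $\hat\bP$ to $I:=\{-s-1<\bar\phi_Q\le-s\}$ is a copy of $\bP^\fr_Q$. Its restriction to $\{\phi(x)=i\}$ is the SOS probability with $x$ frozen at height $i$.

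By Proposition \ref{moments}(iii), $\hat\bP[I,\ \max|\phi|>s']\le r^Ce^{-cs'}$. If $Q$ is bad and $\max|\phi|\le s'$, then some site has a height in $[1,s']$. By Lemma \ref{bad}, this event has mass at most $s'r^4e^{-cs^2}$. Both bounds are smaller than any power of $r$, while $\bE^\fr_Q[e^{2tX}]\le r^C$. By the Cauchy--Schwarz inequality, these two events contribute $o(1)$ to $\bE^\fr_Q[e^{tX}]$.

On the rest of $I$, explore from the inner boundary of $Q$, and fix a site $x$ of this boundary. We have $|\phi(x)|\le s'$, $\cC\cap Q^\circ=\emptyset$ and $X\le\bar\phi_A+s+1$. Given the exploration, (M) and monotonicity bound the mean of $e^{t\bar\phi_A}$ by $\bE_{Q\setminus\cC}[e^{t\bar\phi_A}]\le\bE_Q[e^{t\bar\phi_A}]$. Summing over the values of $\phi(x)$, the contribution is at most $(2s'+1)e^{t(s+1)}\bE_Q[e^{t\bar\phi_A}]$. This proves \eqref{freedir}.
\end{proof}

\subsection{The cost of staying low}

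For a probability $\bbP$ on $\bbZ^{\gL_N}$, define its cost by
$$\cE(\bbP):=\Ent(\bbP|\bP_N)+\bbE[\bar H(\cA)].$$
When $r$ divides $N$, the \emph{$r$-blocks} are the squares of side $r$ which tile $\gL_N$. The next proof is a multiscale argument in the spirit of \cite{BDG}.

\begin{proposition}\label{repulsion}
Fix $\delta,\eta>0$ and an integer $K>\max(1,11/\delta)$. Let $L=M^K$ with $M$ large, and let $N$ be a large multiple of $L$. If $\cE(\bbP)\le N^2L^{-2-\delta}$, then the expected proportion of $L$-blocks $Q$ with $\bar\phi_Q\le\kappa^{-1}z_*\log L$ is at most $\eta$.
\end{proposition}

\begin{proof}
Here $o(1)$ refers to $M\to\infty$. Set $r_i:=M^{K-i}$, $s:=(\log L)^{2/3}$ and
$$m_0:=\kappa^{-1}z_*\log L,\qquad k_i:=\lceil m_i+s\rceil,\qquad m_{i+1}:=k_i-a\kappa g\log M.$$
Let $f_i$ be the expected proportion under $\bbP$ of $r_i$-blocks with $\bar\phi_Q\le m_i$. Suppose that $f_0>\eta$. We show by induction that
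\begin{equation}\label{induc}
f_i\ge M^{-ia^2\omega-o(1)}\qquad(0\le i\le K-1).
\end{equation}

Assume \eqref{induc} for some $i$, and let $n:=(N/r_i)^2$. Let $\bP':=\bP^{k_i}_N$. Add the open edges at level $k_i$ to both $\bbP$ and $\bP'$, which does not change their relative entropy. By \eqref{bc}, for large $N$,
$$\Ent(\bbP|\bP')\le\mathfrak e:=2N^2L^{-2-\delta}=2nM^{-2i}L^{-\delta}.$$
Since $a^2\omega\le2$ and $L^\delta\ge M^{11}$, we have $\mathfrak e\le nf_iM^{-10}$ for large $M$.

Let $W$ be the number of bad $r_i$-blocks. Expanding $e^W$ as a product and using Lemma \ref{bad} gives $\log\bE'[e^W]\le2nr_i^2e^{-cs^2}$. Hence $\bbE[W]\le\mathfrak e+2nr_i^2e^{-cs^2}\le nf_i/2$. Explore from the frozen vertices and the inner boundaries of all $r_i$-blocks. Let $\cG$ be the set of blocks with $\cC\cap Q^\circ=\emptyset$. It contains every block with $\bar\phi_Q\le m_i$ that is not bad, so $\bbE[|\cG|]\ge nf_i/2$.

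Under $\bP'$, given the exploration, the fields in distinct blocks are independent, with boundary conditions at most $k_i$. Let $Y_Q\in[0,1]$ be a function of the field in $Q$ whose conditional mean is at least $p$ when $Q\in\cG$. From $e^{-Y}\le1-Y/2$ we get $\bE'[\exp\sum_{Q\in\cG}(p/2-Y_Q)]\le1$. The entropy inequality then gives
\begin{equation}\label{step}
\bbE\Big[\sum_QY_Q\Big]\ge\frac{p\,nf_i}4-\mathfrak e.
\end{equation}

If $i<K-1$, let $Y_Q$ be the proportion of $r_{i+1}$-blocks $A\subset Q$ with $\bar\phi_A\le m_{i+1}$. At least $1/20$ of the $r_{i+1}$-blocks of $Q$ lie in $(Q^\circ)^\circ$. By monotonicity and Proposition \ref{dirichlet} with $y=a\kappa g$, we can take $p=M^{-a^2\omega-o(1)}$. The left-hand side of \eqref{step} is $nf_{i+1}$, and $\mathfrak e$ is negligible. This proves \eqref{induc}.

If $i=K-1$, let $Y_Q$ indicate that both ends of a fixed edge of $Q^\circ$ are in $\cA$. We have $k_i\ge0$ and
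$$\kappa k_i=(z_*-2a\omega+2a\omega/K+o(1))\log L.$$
By \eqref{spike} we can take $p=\frac14e^{-6\gb k_i}\ge L^{-\frac32(z_*-2a\omega)-9/K-o(1)}$. Also $f_i\ge L^{-a^2\omega-o(1)}$ and $n=N^2L^{-2/K}$. By \eqref{algebra} and \eqref{step},
$$\bbE[e(\cA)]\ge N^2L^{-2-11/K-o(1)}-2N^2L^{-2-\delta}.$$
As $11/K<\delta$ and $\bar H(\cA)\ge c_1e(\cA)$, this contradicts the bound on $\cE(\bbP)$.
\end{proof}

\subsection{Proof of Theorem \ref{expo}}

Let $\nu_0:=\liminf_{u\to0+}\log\bar\tf(u)/\log u$. Propositions \ref{low} and \ref{easy} give $3\le\nu_0\le\nu(\omega)$. It remains to show that $\nu_0\ge\nu(\omega)$.

Fix $\gep\in(0,1/2)$ and $t\in(0,\kappa)$. Let $\delta\in(0,\gep)$ be small in terms of $\gep$ and $t$, and let $K>11/\delta$. For small $u$, choose $L=M^K$ and a multiple $\ell$ of $L$ such that
$$\ell=u^{-(\nu_0-\gep)/2+o(1)},\qquad L=\ell^{1-\delta+o(1)}.$$
Then $\bar\tf(u/\gep)\le\ell^{-2}$. Let $N$ be a large multiple of $\ell$, and let $n:=(N/\ell)^2$. Let $x_Q$ be a central site of each $\ell$-block $Q$, and let $G$ be the event that $\phi(x_Q)\le0$ for all $Q$.

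\emph{Forcing one contact per block is cheap.} Let $h=h_*+u$. By FKG, $\bP_{\gL,h}[\phi(0)=0]$ decreases, as $\gL\uparrow\bbZ^2$, to a limit $\rho$. This limit is the asymptotic contact fraction in $\gL_N$. By convexity in $h$ and $\bar\tf(0)=0$, we have $\rho\ge\bar\tf(u)/u$. By FKG again, and since $\bE_N[e^{\Phi_u}]\ge1$ for large $N$,
$$\rho^n\le\bP_{N,h}[G]\le\bE_N[e^{\Phi_u}\ind_G].$$
Let $\bbP$ be the probability proportional to $e^{\Phi_u}\ind_G\bP_N$. The last display reads $\cE(\bbP)-u\bbE[|\cA|]\le n\log(1/\rho)$. The entropy inequality gives
$$(u/\gep)\bbE[|\cA|]-\cE(\bbP)\le\log\bE_N[e^{\Phi_{u/\gep}}]\le2n.$$
Combining the two, we obtain
\begin{equation}\label{cheap}
(1-\gep)\cE(\bbP)\le n\big(\log(u/\bar\tf(u))+1\big).
\end{equation}

\emph{The contacts are made from a large height.} By \eqref{cheap} and Proposition \ref{low}, $\cE(\bbP)\le Cn\log\ell\le N^2L^{-2-\delta}$ for small $u$. Apply Proposition \ref{repulsion} with $\eta=\gep$. In each $\ell$-block $Q$, choose the $L$-block $B_Q$ whose average is least likely to be at most $\kappa^{-1}z_*\log L$. Set $X_Q:=\bar\phi_{B_Q}-\phi(x_Q)$. Since $\bbP[G]=1$,
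$$\bbE\Big[\sum_Q(X_Q)_+\Big]\ge(1-\gep)\,n\,\kappa^{-1}z_*\log L.$$
By Proposition \ref{moments}(i), (iii) and H\"older's inequality, $\bE^\fr_Q[e^{tX_Q}]\le\ell^{\omega+\gep}$ for small $u$, provided $\delta$ was chosen small enough. Expanding the product and using \eqref{cut},
$$\bE_N\Big[e^{t\sum_Q(X_Q)_+}\Big]\le\bE_N\Big[\prod_Q(1+e^{tX_Q})\Big]\le(1+\ell^{\omega+\gep})^n.$$
The entropy inequality now gives
$$\cE(\bbP)\ge n\Big(\frac t\kappa(1-\gep)^2z_*-\omega-\gep-o(1)\Big)\log\ell.$$

Insert this in \eqref{cheap}, divide by $n\log(1/u)$ and let $u\to0$. Then let $\gep\to0$ and $t\to\kappa$. We obtain $\nu_0-1\ge(z_*-\omega)\nu_0/2$. By \eqref{algebra}, this is $\nu_0\ge\nu(\omega)$. \qed

\section{Localized surfaces}\label{loc}

We now prove Theorem \ref{order}. In the rough case, Theorem \ref{dicho}, Lemma \ref{compare}(ii) and Proposition \ref{moments}(i) give $g\ge c_0$, that is $\omega\ge8c_0\gb^2$. In the other cases, the upper bound is Proposition \ref{easy}. For the lower bound we show that, for $x\sim y$ and $n\ge0$,
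\begin{equation}\label{pair}
\limsup_{\gL\uparrow\bbZ^d}\bP_\gL[\phi(x)\ge n,\ \phi(y)\ge n]\le Ce^{-(4d-2)\gb n}.
\end{equation}
We then conclude as in \cite[Section 5]{L1}. By \eqref{bc} we may use the boundary condition $n$ in Lemma \ref{rep}. Jensen's inequality, symmetry, \eqref{spike} and \eqref{pair} give
$$\bar\tf(u)\ge\tfrac12ue^{-2d\gb n}-Ce^{-(4d-2)\gb n}.$$
It remains to take $e^{-(2d-2)\gb n}$ comparable to a small multiple of $u$.

\subsection{Proof of \eqref{pair} for $d\ge3$}

Let $A=\{x,y\}$ with $y=x+e_1$. Let $\Sigma$ be the sum of $\phi$ over the $4d-2$ neighbors of $A$. Let $\bP'$ and $\cZ'$ refer to the model in $\gL$ with zero boundary condition, from which $A$ and its edges have been deleted. For $w\in A$ and a neighbor $z\notin A$, use $|\phi(w)-\phi(z)|\ge\phi(w)-\phi(z)$. This gives
$$\cZ_\gL\,\bP_\gL[\phi\ge n\text{ on }A]\le Ce^{-(4d-2)\gb n}\cZ'\,\bE'[e^{\gb\Sigma}].$$
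By transience, each neighbor $z$ is the source of a unit current of finite energy in $\bbZ^d\setminus A$. So $\bE'[\phi(z)^2]\le C$ by \eqref{crude}. Setting $\phi=0$ on $A$ and using Jensen's inequality gives $\cZ_\gL\ge c\cZ'$. By \eqref{crude}, it now suffices to find a current $j$ on $\bbZ^d\setminus A$ with $\|j\|_2<\infty$, $\|j\|_\infty\le3/4$, and $\Sigma=\langle j,\nabla\phi\rangle$ for all finitely supported $\phi$.

Attach two half-lines to each neighbor of $A$. For $x\pm e_i$ with $i\ge2$, use the directions $\pm e_i$ and $-e_1$. For $y\pm e_i$ with $i\ge2$, use $\pm e_i$ and $e_1$. For $x-e_1$ and $y+e_1$, use $e_2$ and $-e_2$. These half-lines are edge-disjoint and avoid $A$. Send mass $1/2$ along each, and deposit it uniformly on the first $m$ sites. Then carry the deposited mass to infinity by the gradient of the Green function of $\bbZ^d$. The energy of this second current tends to $0$ as $m\to\infty$, because the Green function vanishes at infinity. It has no divergence on $A$, so it can be rerouted around $A$ within a fixed box, which multiplies its norm by at most a constant. For large $m$, the sum of the two currents has the required properties. \qed

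\subsection{Proof of \eqref{pair} for $d=2$}

Work under the measure $\bP$ of Theorem \ref{dicho}, with the open edges at level $0$. In finite volume, given $|\phi|$, the signs form an Ising model with couplings $\gb\min(|\phi(x)|,|\phi(y)|)$. The open edges are its Fortuin--Kasteleyn edges in the positive clusters. So the probability that two sites are joined by an open path is at most their sign correlation. By Theorem \ref{dicho}, it decays exponentially under $\bP$.

Let $A$ be a connected set of three sites, and let $Q_r$ be increasing squares of side $r$ centered at $A$. Let $R$ be the first $r\ge r_0$ such that no open path joins $A$ to $Q_r^c$, where $r_0$ is a large constant. Then $\bP[R\ge r]\le Ce^{-cr}$. Take $t\in(7\gb,8\gb)$. By (M), monotonicity and Proposition \ref{moments}(i),
$$\bE[e^{t\bar\phi_A};R\le r]\le\bE_{Q_r}[e^{t\bar\phi_A}]\le r^C.$$
Applying H\"older's inequality on each event $\{R=r\}$ gives $\bE[e^{7\gb\bar\phi_A}]<\infty$. Hence $\bP[\phi\ge n\text{ on }A]\le Ce^{-7\gb n}$.

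Let $q_n:=\bP[\phi(x)\ge n,\phi(y)\ge n]$. If both heights exceed $n$ and the six neighbors have height at most $n$, then lowering $x$ and $y$ by one decreases the energy by $6$. Thus $q_{n+1}\le e^{-6\gb}q_n+Ce^{-7\gb n}$, and so $q_n\le Ce^{-6\gb n}$. \qed

\appendix

\section{Proof of Proposition \ref{spectral}}\label{appA}

\subsection{Plane waves}

For $\xi\in[-\pi,\pi]^2$ and $p\in\mathbb C^2$, let $j_{\xi,p}(x,x+e_i):=p_ie^{\mathrm i\xi\cdot x}$. For complex currents set $V(j):=\bE[|\langle j,\nabla\phi\rangle|^2]$. The quantity $V^\fr_\gL(j_{\xi,p})$ is invariant under translations of $\gL$.

Consider rectangles with sides parallel to the axes or to the diagonals. Pack a large rectangle $\gL$ with translates of a fixed rectangle $\gL'$ whose shorter side is $w$. By \eqref{cut}, as both sides of $\gL$ tend to infinity,
$$\limsup|\gL|^{-1}V^\fr_\gL(j_{\xi,p})\le|\gL'|^{-1}V^\fr_{\gL'}(j_{\xi,p})+C|p|^2/w.$$
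So $\sigma(\xi,p):=\lim|\gL|^{-1}V^\fr_\gL(j_{\xi,p})$ exists, is the same for all such sequences of rectangles, and is upper semicontinuous in $\xi$. In particular $v=\sigma(0,e_1)$ exists. By symmetry, $\sigma(0,p)=v|p|^2$ for real $p$.

The square $\gL_N$ has at most $2N^2$ edges, and its space of gradients has dimension $N^2-1$. Lemma \ref{compare}(iii) gives $V^\fr_N(j_{0,e_1})+V^\fr_N(j_{0,e_2})\le3N^2/\gb^2$. Hence $v\le3/(2\gb^2)$.

Let $\xi\ne0$. If $\sum_ip_i(e^{-\mathrm i\xi_i}-1)=0$, then $j_{\xi,p}$ is a sum of circulations around plaquettes with bounded coefficients. In a square, only boundary edges contribute to $\langle j_{\xi,p},\nabla\phi\rangle$, so $\sigma(\xi,p)=0$ by \eqref{crude}. Since $\sigma(\xi,\cdot)$ is a nonnegative Hermitian form, we can write
\begin{equation}\label{defS}
\sigma(\xi,p)=S(\xi)\Big|\sum_ip_i(e^{-\mathrm i\xi_i}-1)\Big|^2.
\end{equation}
The function $S$ has the symmetries of the square.

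Write $\langle f,\phi\rangle=\langle j,\nabla\phi\rangle$ with $j$ finitely supported. By Parseval's identity,
$$N^{-2}\sum_{z\in\bbZ^2}V^\fr_N(j(\cdot-z))=\int N^{-2}V^\fr_N(j_{\xi,\hat j(\xi)})\frac{\dd\xi}{(2\pi)^2}.$$
The left-hand side tends to $\mu[\langle f,\phi\rangle^2]$. Dominated convergence and \eqref{defS} give the identity in \eqref{fourier}.

Set $\Delta(\tau):=2-2\cos\tau$. Upper semicontinuity of $\sigma(\cdot,e_2)$ at $0$ gives
\begin{equation}\label{axis}
\Delta(\tau)S(0,\tau)\le v+o(1)\qquad(\tau\to0).
\end{equation}

\subsection{Transfer operators}

We compute $\sigma$ in strips, letting the length $\ell$ tend to infinity before the width $W$. We use two kinds of strips. In each, $\zeta_t$ denotes the heights on a slice, modulo constants.

In the \emph{horizontal} strip $\lint0,\ell\rint\times\lint1,W\rint$, the slices are the columns. In the \emph{diagonal} strip $\{0\le x_1+x_2\le2\ell,\ |x_1-x_2|\le W\}$, the slices are the layers $x_1+x_2=2t$. Under the free measure, $(\zeta_t)$ has a law proportional to $w(\zeta_0)\prod_tT(\zeta_t,\zeta_{t+1})w(\zeta_\ell)$, where $w$ is positive and bounded.

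The kernel $T$ is symmetric and positive semidefinite in both cases. In the horizontal case, $w^2$ is the weight of the vertical edges and $T(\zeta,\zeta')=w(\zeta)J(\zeta-\zeta')w(\zeta')$. The function $J$ is positive definite because $e^{-\gb|\cdot|}$ is positive definite on $\bbZ$. In the diagonal case, $w=1$ and $T=JJ^*$, where $J$ is the kernel from an even layer to the next odd layer.

The entries of $T$ are positive, and summable against any polynomial weight. So $T$ is compact, and by the Perron--Frobenius theorem its top eigenvalue is simple and isolated. Normalize this eigenvalue to $1$, and let $\varphi$ be the positive unit eigenvector.

Let $X_t$ be the translates of a linear function of the gradients in slices $t$, $t+1$ and between them. They are centered. By the spectral gap, their covariances decay exponentially, uniformly in $\ell$. Far from the ends of the strip, they converge to the covariances $c_n$ of the stationary chain. Therefore
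\begin{equation}\label{density}
\lim_{\ell\to\infty}\frac1\ell\bE^\fr\Big[\Big|\sum_te^{\mathrm i\tau t}X_t\Big|^2\Big]=\sum_{n\in\bbZ}c_ne^{\mathrm i\tau n}.
\end{equation}

\emph{The horizontal strip.} Fix $\xi_2\ne0$ and let $X_t:=\sum_ye^{\mathrm i\xi_2y}(\phi(t,y+1)-\phi(t,y))$. This is a function $X$ of $\zeta_t$. By the spectral theorem, $c_n=\langle X\varphi,T^{|n|}X\varphi\rangle=\int\lambda^{|n|}\varrho(\dd\lambda)$ for a positive measure $\varrho$ on $[0,1)$. So \eqref{density} equals
$$\int\frac{1-\lambda^2}{(1-\lambda)^2+\lambda\Delta(\tau)}\,\varrho(\dd\lambda).$$
The inverse of this integral is a harmonic mean of positive affine functions of $\Delta(\tau)$, and is thus concave in $\Delta(\tau)$. Divide by $W$ and let $W\to\infty$. By \eqref{defS},
\begin{equation}\label{concave}
1/S(\tau,\xi_2)\in(0,\infty]\quad\text{is a concave function of }\Delta(\tau).
\end{equation}

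\emph{The diagonal strip.} Let $X_t$ be the sum of the gradients on all edges between slices $t$ and $t+1$. Let $T'$ be the kernel $T$ with $X_t$ inserted in the sum which defines it. Reflection in the middle layer changes the sign of $X_t$, so $T'$ is antisymmetric. For $n\ge1$,
$$c_n=\langle\varphi,T'T^{n-1}T'\varphi\rangle=-\langle T'\varphi,T^{n-1}T'\varphi\rangle\le0.$$
Hence \eqref{density} is smallest at $\tau=0$. The current defining $\sum_tX_t$ is $j_{0,(1,1)}$. The current defining $\sum_te^{2\mathrm i\tau t}X_t$ differs from $j_{(\tau,\tau),(1,1)}$ by at most $|\tau|$ on each edge. Letting $W\to\infty$ and using \eqref{crude}, we get $\sigma((\tau,\tau),(1,1))^{1/2}\ge\sqrt{2v}-C|\tau|$. By \eqref{defS},
\begin{equation}\label{diag}
2\Delta(\tau)S(\tau,\tau)\ge v-o(1)\qquad(\tau\to0).
\end{equation}

\subsection{Conclusion}

We may assume that $v>0$ and $0<\xi_2\le\xi_1$. Set $\lambda:=\Delta(\xi_2)/\Delta(\xi_1)\in(0,1]$. By \eqref{concave}, \eqref{axis} and \eqref{diag}, as $\xi\to0$,
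$$\frac\lambda{S(\xi_1,\xi_2)}\le\frac1{S(\xi_2,\xi_2)}-\frac{1-\lambda}{S(0,\xi_2)}\le\frac{\Delta(\xi_2)}v\big(1+\lambda+o(1)\big).$$
The error term is uniform in $\lambda$. Dividing by $\lambda$ gives
$$1/S(\xi)\le(1+o(1))\big(\Delta(\xi_1)+\Delta(\xi_2)\big)/v,$$
which is the inequality in \eqref{fourier}. \qed

\section{Proof of Proposition \ref{moments}}\label{appB}

We use the following fact. If $f$ has zero sum, is supported in a square of side $r$ and satisfies $|f|\le C/r^2$, then $\langle f,\phi\rangle=\langle j,\nabla\phi\rangle$ for a current in this square with $|j|\le C'/r$. To construct $j$, equalize $f$ along the rows and then along the columns.

\subsection{Proof of (ii) and (iii)}

For (iii), join $A$ to $Q$ by $O(1+\log(r/r'))$ nested squares whose sides double, except possibly at the last step. Apply the fact above to each consecutive pair. The total current satisfies $\|j\|_\infty\le C/r'$ and $\|j\|_2^2\le C(1+\log(r/r'))$. We conclude by \eqref{crude}.

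For (ii), let $r'$ be the side of $A$. The Fourier transform of the uniform law on $A$ has modulus at least $1-Cr'|\xi|$. For $Q$, the modulus is at most $C/(r|\xi|)$. Restrict the integral in \eqref{fourier} to $R/r\le|\xi|\le1/(Rr')$. Let $r\to\infty$, and then $R\to\infty$.

\subsection{Slowly varying currents}

Let $Dj$ be the collection of differences of $j$ between edges which are translates of each other by a unit vector. Given $\gep>0$ and $\gb'<\gb$, we claim that there are $R$ and $C$ such that
\begin{equation}\label{slow}
\Psi^\fr_Q(j)\le\Big(\frac v2+\gep\Big)\|j\|_2^2+C\big(\|j\|_4^4+\|Dj\|_2^2\big)
\end{equation}
whenever $\|j\|_\infty\le\gb'$ and $j$ vanishes within distance $R$ of $Q^c$.

Let $B$ be a square of side $R$, and compute norms in $B$. The function $\Psi^\fr_B$ is even and smooth on $\{\|j\|_\infty\le\gb'\}$. So $\Psi^\fr_B(j)\le\frac12V^\fr_B(j)+C_R\|j\|_4^4$. Write $j$ as the sum of its orthogonal projection $j_{0,p}$ on constant currents and a remainder. The remainder has norm at most $C_R\|Dj\|_2$. By symmetry, $V^\fr_B(j_{0,p})=(v+o(1))\|j_{0,p}\|_2^2$ as $R\to\infty$. Thus \eqref{slow} holds in $B$, with $\gep/2$ in place of $\gep$, when $R$ is large. Now apply \eqref{cut} along a grid of mesh $R$. For some translate of the grid, the cut edges carry at most $\|j\|_2^2/R$ of the energy, and so contribute at most $C_{\gb'}\|j\|_2^2/R$. This proves \eqref{slow}.

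\subsection{Proof of (i)}

Let $j^0$ be the multiple of the gradient of the potential kernel of $\bbZ^2$ for which $\langle j^0,\nabla\phi\rangle=\phi(0)$ for finitely supported $\phi$. By the expansion of this kernel \cite[Theorem 4.4.4]{LL},
$$j^0(x,x+e_i)=-\frac{x_i}{2\pi|x|^2}+O(|x|^{-2}).$$
Place the origin in $A$. We construct a current $j^A$ with $\langle j^A,\nabla\phi\rangle=\bar\phi_A$ for finitely supported $\phi$.

In case (L), let $j^A$ be the convolution of $j^0$ with the uniform law on $A$. Then $\|j^A\|_\infty\le C/r'$. In case (S), set $r'=1$. The edges leaving $A$ extend to $b(A)$ edge-disjoint half-lines. Send mass $1/b(A)$ along each, and deposit it uniformly on the first $m$ sites. Add the convolution of $j^0$ with the deposited mass. Then $\|j^A\|_\infty\le1/b(A)+C(\log m)/m$. We fix $m$ so large that $|t|\,\|j^A\|_\infty<\gb$.

In both cases $|j^A|\le C/(r'+|x|)$, and $j^A=j^0+O(r'/|x|^2)$ for $|x|\ge2r'$. Multiply $j^A$ by a $(C/r)$-Lipschitz cutoff which equals $1$ for $|x|\le r/20$ and $0$ for $|x|\ge r/10$. The resulting current $j$ satisfies
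$$\|j\|_2^2\le\frac1{2\pi}\log(r/r')+C,\qquad\|j\|_4^4+\|Dj\|_2^2\le C.$$
By \eqref{slow}, $\Psi^\fr_Q(tj)\le((1-\theta)gt^2/2+o(1))\log r$, and the same holds for slightly larger $|t|$.

Finally, $\langle j,\nabla\phi\rangle=\bar\phi_A-\langle f,\phi\rangle$, where $f$ is supported in $Q$, has sum $1$ and satisfies $|f|\le C/r^2$. By the fact above and \eqref{crude}, each exponential moment of $\langle f,\phi\rangle-\bar\phi_Q$ is bounded as $r\to\infty$. H\"older's inequality gives the bound under $\bP^\fr_Q$. Under $\bP_Q$, each exponential moment of $\bar\phi_Q$ is bounded too, since the uniform mass on $Q$ can be carried to the boundary along the rows. The second bound follows from \eqref{cut} and H\"older's inequality. \qed

\end{document}
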